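\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inndiag}{Inndiag}
\DeclareMathOperator{\Outdiag}{Outdiag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Lefschetz characters and the strong forms of Quillen's conjecture}
\author{Claude}
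\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational form of Quillen's conjecture says that the poset $\A_p(G)$ of a finite group with $O_p(G)=1$ is not $\QQ$-acyclic. We study how far this conclusion can be strengthened. For $p\geq 5$ and $O_p(G)=O_{p'}(G)=1$, we prove that the reduced Lefschetz character of $\A_p(G)$ is nonzero. For every $p$, we replace Piterman's inductive reduction to $O_{p'}(G)=1$ by an unconditional inequality of Betti numbers. We then disprove the Euler characteristic version of the conjecture at every prime, even for solvable groups, and the Lefschetz character version at $p=2$. The last result answers a question of Robinson.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. The nontrivial elementary abelian $p$-subgroups of $G$ form a poset $\A_p(G)$, on which $G$ acts by conjugation. Quillen \cite{Qui78} conjectured that this poset is contractible only when $O_p(G)\neq 1$. Consider the virtual character
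\[\Lambda_G(g)=\sum_{i\geq -1}(-1)^{i+1}\operatorname{tr}\big(g,\tilde H_i(\A_p(G),\QQ)\big),\]
which is the reduced Lefschetz character up to sign, and put $e(G)=\Lambda_G(1)=1-\chi(\A_p(G))$. Each of the following versions of the conjecture implies the one above it.

\medskip
\begin{tabular}{cl}
($\QQ$-QC) & If $O_p(G)=1$ then $\tilde H_*(\A_p(G),\QQ)\neq 0$.\\
(L-QC) & If $O_p(G)=1$ then $\Lambda_G\neq 0$.\\
(E-QC) & If $O_p(G)=1$ then $e(G)\neq 0$.
\end{tabular}
\medskip

Aschbacher and Smith \cite{AS93} obtained ($\QQ$-QC) for $p>5$, subject to a condition on unitary components. The main theorem of Piterman's article \cite{Pit21} shows that, at any prime, a minimal counterexample has $O_{p'}(G)=1$. Odd primes were completed by Piterman and Smith \cite{PS25} and D\'iaz Ramos \cite{DR23}. After further reductions at $p=2$ \cite{Pit26}, a recent preprint of OpenAI \cite{OAI26} presents a proof of ($\QQ$-QC) in general.

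The stronger versions do not follow from these results, since homology in different degrees may cancel. Version (E-QC) appears in \cite[(1.4)]{JM12}, and Hawkes and Isaacs \cite{HI88} proved it for $p$-solvable groups with abelian Sylow $p$-subgroups. Version (L-QC) says that Webb's generalized Steinberg module is nonzero. It holds for simple groups by Aschbacher and Kleidman \cite{AK90}, and their method of Robinson subgroups reaches further groups with restricted components \cite{AS93,PS25}. Robinson \cite[Section 4]{Rob20} records the general case as an open question.

In this article we apply the attachment process of \cite{Pit21} to fixed point posets, which expresses $\Lambda_G$ in terms of centralizers. Our first result gives the stronger conclusion for all the groups left by Piterman's reduction, provided that $p\geq 5$.

\begin{mainthm}\label{thmL}
Let $p\geq 5$. If $O_p(G)=O_{p'}(G)=1$, then $\Lambda_G\neq 0$. More generally, $\Lambda_G\neq 0$ whenever $O_p(G/O_{p'}(G))=1$.
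\end{mainthm}

There is no inductive hypothesis and no condition on the components. We remove the subgroups that permute components by summing $\Lambda_G$ against $p$-th roots of unity. Linear and unitary components with diagonal automorphisms of order $p$ are handled by evaluating at a suitable unipotent element.

Next we strengthen the reduction itself. Fix a field $k$ and let $b(G)=\dim_k\tilde H_*(\A_p(G),k)$.

\begin{mainthm}\label{thmB}
For every prime $p$ and every normal $p'$-subgroup $L$ of $G$,
\[b(G)\ \geq\ b(G/L)+p\,\big|\,b(C_G(L))-b(G/L)\,\big|.\]
In particular, $b(G)\geq b(C_G(L))$.
\end{mainthm}

Equality holds in the displayed bound for $G=S_3$, $L=C_3$ and $p=2$. For solvable $L$ the theorem follows quickly from the wedge formula of Pulkus and Welker \cite{PW00}, and we reduce to that case by a retraction.

Theorem \ref{thmB} contains \cite[Theorem 1]{Pit21}. Indeed, let $O_p(G)=1$ and $L=O_{p'}(G)\neq 1$. Either $C_G(L)$ is a proper subgroup with trivial $p$-core, or $G/L$ is a proper central quotient with trivial $p$-core. The hypothesis of that theorem then gives $b(G)>0$, with $k=\QQ$ in the rational version and with some field $k$ in the integral one.

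\begin{maincor}\label{cor}
Let $p\geq 5$, $O_p(G)=1$ and $C=C_G(O_{p'}(G))$. Then $\Lambda_C\neq 0$ and $b(G)\geq b(C)>0$.
\end{maincor}

In particular we get a new proof of ($\QQ$-QC) for $p\geq 5$. It uses the classification of finite simple groups, but none of \cite{AS93,DR23,OAI26,PS25}.

Finally, we show that both strong versions are false in general.

\begin{mainthm}\label{thmLfalse}
(L-QC) fails for $p=2$. Let $K_1=PGL_2(81)\rtimes C_2$ and $K_2=AGL_1(169)\rtimes C_2$, where $C_2$ acts by field automorphisms. Let $G$ be the kernel of the product of the four projections of $K_1\times K_2\times K_2\times K_2$ onto $C_2$. Then $O_2(G)=1$ and $\Lambda_G=0$.
\end{mainthm}

\begin{mainthm}\label{thmEfalse}
(E-QC) fails for every prime $p$. Each of the following classes contains infinitely many groups with $O_p(G)=1$ and $\chi(\A_p(G))=1$:
\begin{enumerate}
\item extensions of an abelian $p'$-group by a $p$-group;
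\item groups with $O_{p'}(G)=1$.
\end{enumerate}
\end{mainthm}

Thus the character cannot be replaced by its degree in Theorem \ref{thmL}, and the Sylow condition cannot be removed from the Hawkes--Isaacs theorem. We do not decide (L-QC) for arbitrary groups at odd primes, nor whether Theorem \ref{thmL} holds for $p\leq 3$.

\section{Preliminary results}

This section collects the known facts that we need, and derives the formula behind our character computations. Simple groups are non-abelian, and are identified with their inner automorphism groups. The empty poset has reduced homology of rank one in degree $-1$. By the Hopf trace formula, $\Lambda_G(g)=-\tilde\chi(\A_p(G)^g)$.

\begin{proposition}\label{known}
The following hold.
\begin{enumerate}
\item If $O_p(G)\neq 1$ then $\Lambda_G=0$.
\item $\Lambda_{G\times H}(g,h)=\Lambda_G(g)\Lambda_H(h)$.
\item $\Lambda_G$ vanishes on elements of order divisible by $p$, and $|G|_p$ divides $e(G)$.
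\item If $p$ divides $|G|$ then $\sum_{g\in G}\Lambda_G(g)=0$.
\item Let $A$ be an elementary abelian $p$-group of rank $s$ acting on a solvable $p'$-group $R$. Then $\A_p(RA)$ is $(s-2)$-connected of dimension $s-1$. If the action is faithful, its top homology is nonzero, so $e(RA)\neq 0$.
\item If $G$ is simple then $\Lambda_G\neq 0$.
\end{enumerate}
\end{proposition}

Parts (1), (2), (3) and (5) come from \cite[2.4, 2.6, Section 4 and 11.2]{Qui78}; the divisibility in (3) is Brown's theorem. Part (4), due to Webb, says that the orbit space has Euler characteristic $1$; this space is in fact contractible \cite{Sym98}. Part (6) is from \cite{AK90}; see also \cite[Section 4]{Rob20}.

The next lemma is a character version of the attachment process in \cite[Section 2]{Pit21}; compare \cite{SW94}. If $E$ is elementary abelian of rank $s\geq 0$, put $\mu(E)=(-1)^sp^{s(s-1)/2}$.

\begin{lemma}\label{attach}
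Let $N$ be normal in $G$ and $g\in N$. Then
\[\Lambda_G(g)=\sum_E\mu(E)\,\Lambda_{C_N(E)}(g),\]
where $E$ runs over the members of $\A_p(C_G(g))\cup\{1\}$ with $E\cap N=1$.
\end{lemma}

\begin{proof}
Let $X=\A_p(G)^g$ and $Y=\{B\in X: B\cap N\neq 1\}$. The map $B\mapsto B\cap N$ gives $Y\simeq\A_p(N)^g$, which accounts for $E=1$. If $E\in X-Y$ then $[E,g]\leq E\cap N=1$. So $X-Y$ consists of the nontrivial subgroups in the sum.

Attach these to $Y$ in order of increasing rank. The link of $E$ is then $\A_p(E)_{<E}*Y_{>E}$. The first factor has reduced Euler characteristic $\mu(E)$. The second is equivalent to $\A_p(C_N(E))^g$, through $B\mapsto B\cap N$ and $B\mapsto BE$. Attaching $E$ increases $-\tilde\chi$ by the reduced Euler characteristic of the link, which is $\mu(E)\Lambda_{C_N(E)}(g)$.
\end{proof}

\section{The kernel on components}

Here we reduce Theorem \ref{thmL} to a statement about simple groups. The prime $p$ is arbitrary, and $O_p(G)=O_{p'}(G)=1$. Hence $N=F^*(G)=L_1\times\dots\times L_n$ is a product of simple groups of order divisible by $p$, and $C_G(N)=1$. Let $H=\bigcap_iN_G(L_i)$. This subgroup was studied homologically in \cite{Seg96,PS22}. For characters there is an exact relation.

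\begin{lemma}\label{kernel}
Let $\CC_i\subseteq L_i$ be subsets such that $\CC_i^x=\CC_j$ whenever $x\in G$ and $L_i^x=L_j$. Let $\CC=\prod_i\CC_i$, and for $g=(g_i)\in N$ let $\nu(g)$ be the number of $i$ with $g_i\in\CC_i$. If $\zeta$ is a primitive complex $p$-th root of unity, then
\[\sum_{g\in N}\zeta^{\nu(g)}\Lambda_G(g)=(\zeta-1)^n\sum_{g\in\CC}\Lambda_H(g).\]
\end{lemma}

\begin{proof}
By Lemma \ref{attach}, the left side is $\sum_E\mu(E)S(E)$, where $E$ runs over the members of $\A_p(G)\cup\{1\}$ with $E\cap N=1$, and
\[S(E)=\sum_{g\in C_N(E)}\zeta^{\nu(g)}\Lambda_{C_N(E)}(g).\]
For an orbit $O$ of $E$ on the components, let $K_O$ be the centralizer of $E$ in $\prod_{i\in O}L_i$. Its order is divisible by $p$, because $E$ is a $p$-group acting on a group of order divisible by $p$. Since $C_N(E)=\prod_OK_O$, the number $S(E)$ is the product of the sums
\[S_O=\sum_{g\in K_O}\zeta^{\nu_O(g)}\Lambda_{K_O}(g),\]
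where $\nu_O$ counts only the indices in $O$.

Suppose $|O|>1$. The coordinates of $g\in K_O$ are conjugate under $E$, so $\nu_O(g)$ is $0$ or $|O|$. In both cases $\zeta^{\nu_O(g)}=1$, and therefore $S_O=0$ by Proposition \ref{known}(4). If $O=\{i\}$, the same proposition gives $S_O=(\zeta-1)\sum_{g\in\CC_i\cap K_O}\Lambda_{K_O}(g)$.

Thus $S(E)=0$ unless $E\leq H$, and then $S(E)=(\zeta-1)^n\sum_{g\in\CC\cap C_N(E)}\Lambda_{C_N(E)}(g)$. Now apply Lemma \ref{attach} to $H$.
\end{proof}

\begin{definition}\label{types}
Let $L$ be simple, $g\in L$ and $C=C_{\Aut(L)}(g)$. We say that $g$ has \emph{type I} if $\Lambda_L(g)\neq 0$ and every element of order $p$ of $C$ lies in $L$. We say that $g$ has \emph{type II} if:
\begin{enumerate}
\item[(a)] the $\Aut(L)$-class of $g$ is a single $L$-class;
\item[(b)] $C$ is solvable, the elements of order $p$ of $C/O_{p'}(C)$ commute, and no element of order $p$ of $C$ centralizes $O_{p'}(C)\cap L$;
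\item[(c)] $\Lambda_M(g)=e(C_M(g))$ whenever $M=C_L(E)$ with $E\in\A_p(C)\cup\{1\}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{criterion}
If every $L_i$ has an element of type I or II, then $\Lambda_G\neq 0$.
\end{proposition}

\begin{proof}
Take the $\Aut(L_i)$-class of such an element in one component from each $G$-orbit, and transport it by conjugation. This gives sets $\CC_i$ as in Lemma \ref{kernel}. It suffices to show that $\Lambda_H$ is a nonzero constant on $\CC$.

Let $I$ be the set of indices where type I was chosen. Put $K=C_H(\prod_{i\in I}L_i)$ and $M=K\cap N=\prod_{i\notin I}L_i$. For $g\in\CC$, let $h$ be its projection to $M$ and $D=C_K(h)$.

Expand $\Lambda_H(g)$ by Lemma \ref{attach}. If a subgroup $E$ in the sum acts nontrivially on some $L_i$ with $i\in I$, then it acts by inner automorphisms. In that case $O_p(C_{L_i}(E))\neq 1$ and its term is zero. The remaining subgroups are those with $E\leq D$ and $E\cap M=1$. By (c), and by Lemma \ref{attach} for the normal subgroup $C_M(h)$ of $D$,
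\[\Lambda_H(g)=\prod_{i\in I}\Lambda_{L_i}(g_i)\cdot\sum_E\mu(E)\,e\big(C_M(h)\cap C_M(E)\big)=\prod_{i\in I}\Lambda_{L_i}(g_i)\cdot e(D).\]
The first factor is nonzero and independent of $g$. By (a), $e(D)$ is also independent of $g$.

The group $D$ embeds in $\prod_{i\notin I}C_i$, where $C_i=C_{\Aut(L_i)}(g_i)$. Let $R=D\cap\prod_{i\notin I}O_{p'}(C_i)$, a solvable normal $p'$-subgroup of $D$. By (b), the elements of order $p$ of $D/R$ commute. Hence $\A_p(D)=\A_p(RA)$ for some elementary abelian $p$-subgroup $A$, possibly trivial. Since $R$ contains each $O_{p'}(C_i)\cap L_i$, condition (b) shows that $A$ is faithful on $R$. So $e(D)\neq 0$ by Proposition \ref{known}(5).
\end{proof}

\section{The simple groups}

In this section $p\geq 5$. We find an element of type I or II in each simple group $L$ of order divisible by $p$, and deduce Theorem \ref{thmL}.

If $p\nmid|\Out(L)|$, Proposition \ref{known}(6) provides an element of type I. Otherwise, by the classification, $L$ is of Lie type over $\FF_q$, with $q=r^f$ and $r$ prime. Write $L_n^\epsilon(q)$ for $L_n(q)$ if $\epsilon=1$ and for $U_n(q)$ if $\epsilon=-1$. We use the following facts \cite[2.5.12 and 4.9.1]{GLS98}.
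\begin{itemize}
\item $p$ divides $|\Outdiag(L)|$ only if $L=L_n^\epsilon(q)$ and $p\mid\gcd(n,q-\epsilon)$.
\item $p$ divides $|\Aut(L):\Inndiag(L)|$ only if $q=q_0^p$. In this case every subgroup of order $p$ outside $\Inndiag(L)$ is $\Inndiag(L)$-conjugate to $\gen\sigma$, where $\sigma$ is a standard field automorphism of order $p$. The centralizer $L_0$ of $\sigma$ in $\Inndiag(L)$ is the adjoint group of the same type over $\FF_{q_0}$.
\end{itemize}

\begin{lemma}\label{field}
If $q=q_0^p$ and $p\nmid|\Outdiag(L)|$, then $L$ has an element of type I.
\end{lemma}

\begin{proof}
Let $\ell$ be the prime given by Lemma \ref{primes} in the appendix, and let $g\in L$ have order $\ell$. As $\ell\nmid|L_0|$, no outer automorphism of order $p$ centralizes $g$. If $p=r$, then $\pm\Lambda_L$ is the Steinberg character \cite[Theorem 3.1]{Qui78}, so $\Lambda_L(g)=\pm|C_L(g)|_p\neq 0$.

Let $p\neq r$, and suppose that $g$ normalizes some $B\in\A_p(L)$. Then $C_B(g)=1$, since $L$ has no element of order $p\ell$. A central extension of $L$ by a $p'$-group acts faithfully on a space $V$ over $\overline\FF_r$, whose dimension $d$ is given in the appendix. The subgroup $B$ lifts uniquely to this extension, and $\gen g$ permutes its nontrivial weights on $V$ in orbits of length $\ell$. Hence $\ell\leq d$. If $L=E_8(q)$ then $V$ is self-dual, and an orbit differs from its inverse because $p$ and $\ell$ are odd, so $2\ell\leq d$. This contradicts Lemma \ref{primes}. Thus $\A_p(L)^g$ is empty and $\Lambda_L(g)=1$.
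\end{proof}

\begin{lemma}\label{diagonal}
If $L=L_n^\epsilon(q)$ and $p\mid\gcd(n,q-\epsilon)$, then $L$ has an element of type I or II.
\end{lemma}

\begin{proof}
Here $n\geq 5$ and $r\neq p$. We choose a partition $\lambda$ of $n$ as follows.
\begin{enumerate}
\item[(i)] Take $(n-1,1)$ if $r\nmid n-1$. Take $(n-3,2,1)$ if $r$ is odd and $r\mid n-1$. Take $(n-4,3,1)$ if $r=2$ and $n\geq 9$ is odd.
\item[(ii)] Take $(p-2,2)$ if $r=2$, $n=p\in\{5,7\}$ and $p\mid f$.
\item[(iii)] Take $(p)$ if $r=2$, $n=p\in\{5,7\}$ and $p\nmid f$.
\end{enumerate}
These cases are exhaustive. The parts are distinct, and the only part divisible by $r$ is the $2$ in (ii). Let $u\in SL_n^\epsilon(q)$ be a block diagonal unipotent matrix of Jordan type $\lambda$, fixed by $\sigma$ if $p\mid f$. We identify $u$ with its image in $L$, and put $V=\overline\FF_r^{\,n}$ and $C=C_{\Aut(L)}(u)$.

Unipotent classes of $GL_n^\epsilon(q)$ are determined by Jordan type. Moreover, the centralizer of $u$ in $GL_n^\epsilon(q)$ is $R\rtimes T$, where $T$ has one factor $C_{q-\epsilon}$ acting by scalars on each block, and
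\begin{equation}\label{order}
|R|=q^{a(\lambda)},\qquad a(\lambda)=\sum_i(\lambda_i-1)+\sum_{i\neq j}\min(\lambda_i,\lambda_j)
\end{equation}
(see \cite{Wal63}). Therefore $C\cap PGL_n^\epsilon(q)=R\bar T$, where $\bar T$ is $T$ modulo scalars.

\medskip
\textbf{Step 1: subgroups on which $u$ has no fixed points.}
Let $B\in\A_p(L)^u$ with $C_B(u)=1$. In case (i), assume also that $u$ is irreducible on $B$. Let $P$ be the Sylow $p$-subgroup of the nilpotent preimage of $B$ in $SL_n^\epsilon(q)$. Commutation in $P$ defines a $u$-invariant alternating form on $B$, which is zero or nondegenerate. In (i) this follows from irreducibility. In (ii) and (iii) it holds because a non-abelian $p$-subgroup of $GL_p(\overline\FF_r)$ is irreducible.

Suppose that the form is zero. Then $Q=[P,u]$ is abelian and maps onto $B$. As $Q=[Q,u]$, the element $u$ fixes no nontrivial weight of $Q$. So the nonzero summand $[V,Q]$ is a sum of modules induced from proper subgroups of $\gen u$, and its Jordan blocks have sizes divisible by $r$. Hence \emph{we are in case (ii) and $\dim[V,Q]=2$}. Also $Q$ is a diagonalizable subgroup of $SL_2$, so it is cyclic and $|B|=p$.

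Suppose that the form is nondegenerate. We argue in the manner of Hall and Higman \cite{HH56}. The span of $P$ is a full matrix algebra, with a basis formed by lifts of the elements of $B$. Thus $V=V_1\otimes V_2$, this algebra is $\End(V_1)$, and $u=u_1\otimes u_2$ with $u_1,u_2$ unipotent. In (ii) and (iii) we have $V=V_1$ and $|B|=p^2$.

Let $s>1$ be the order of $u$ on $B$. By coprime action $u^s$ centralizes $P$, so $u_1$ has order $s$. All orbits of $\gen u$ on $B-\{1\}$ have length $s$. In (i) this is due to irreducibility, and otherwise to the fact that nontrivial $2$-elements of $SL_2(p)$ fix no nonzero vector. Hence $\End(V_1)$ is the sum of a one-dimensional module and a free $\gen{u_1}$-module. A Jordan block $J_a$ of $u_1$ of size $a<s$ gives a summand $\End(J_a)$ with $a$ blocks and dimension $a^2<as$, which is not free. So $u_1$ has at most one block of size less than $s$. This excludes (ii), where both blocks are smaller than $s$.

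In case (i), $u_1$ has no block of size $s$, since $J_s\otimes V_2$ would be induced from $\gen{u^s}$. Hence $V_1=J_a$ with $a\geq p$. As $\lambda$ has a part $1$, the trivial module is a summand of $J_a\otimes J_b$ for some block $J_b$ of $u_2$. By \cite[Theorem 2.1]{BC86}, two indecomposable modules whose tensor product has a trivial summand are dual, so $b=a$. Then $u$ has at least $a\geq 5$ blocks, a contradiction. Hence \emph{we are in case (iii), $|B|=p^2$ and $P$ is irreducible}.

\medskip
\textbf{Step 2: in case (iii), $u$ has type I.}
Here $\bar T=1$ and $p\nmid f$, so $C$ is a $p'$-group. Let $U$ be a Sylow $2$-subgroup of $L$ containing $u$. If $U$ normalizes $B\in\A_p(L)$, then $C_B(u)=1$. By Step 1, $|B|=p^2$ and $P$ is irreducible, so $U$ is faithful on $B$. This is impossible, since $|U|\geq 2^{10}$ and $|GL_2(p)|_2=32$. Thus $\A_p(L)^U$ is empty, and $\Lambda_L(u)\equiv e(L)\equiv 1\pmod 2$.

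\medskip
\textbf{Step 3: in cases (i) and (ii), conditions (a) and (b) hold.}
The parts of $\lambda$ have greatest common divisor $1$, so the determinant maps $T$ onto $C_{q-\epsilon}$. The elements of Jordan type $\lambda$ therefore form one $L$-class. Automorphisms preserve Jordan type, and (a) follows.

The group $C$ is solvable, with $R\leq L$ and $R\bar T_{p'}\leq O_{p'}(C)$. Put $\sigma=1$ if $p\nmid f$. The elements of order $p$ of $C$ lie in $R\bar T\gen\sigma$, whose image in $C/O_{p'}(C)$ is isomorphic to $\bar T_p\gen\sigma$. Each element of $\gen\sigma$ acts on $\bar T_p$ as a power map with exponent $c\equiv 1\pmod p$. Since $p$ is odd, $1+c+\dots+c^{p-1}$ is $p$ times a number prime to $p$. Hence $(t\sigma^j)^p=1$ if and only if $t^p=1$, for $t\in\bar T_p$. All such elements commute.

Let $x\in C$ have order $p$. If $x\in R\bar T$, we may conjugate it into $\bar T$. Applying \eqref{order} to its eigenspaces gives $|C_R(x)|<|R|$. Otherwise $\gen x$ is conjugate to $\gen\sigma$, and \eqref{order} over $\FF_{q_0}$ gives $|C_R(x)|\leq q_0^{a(\lambda)}<|R|$. This proves (b).

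\medskip
\textbf{Step 4: in cases (i) and (ii), condition (c) holds.}
Let $M=C_L(E)$ be as in (c) and $X=\A_p(M)^u$. In case (i), Step 1 and Maschke's theorem give $X=\A_p(C_M(u))$.

In case (ii), the map $B\mapsto C_B(u)$ shows that $X_0=\{B\in X:C_B(u)\neq 1\}$ is equivalent to $\A_p(C_M(u))$. By Step 1, each $B\in X-X_0$ has order $p$. It is therefore enough to contract $X_{>B}$.

With $Q$ as in Step 1, the eigenspaces of $Q$ are $C_V(Q)$, of dimension $p-2\geq 3$, and two lines spanning $[V,Q]$. Since $q=q_0^p$ and $p\mid q-\epsilon$, we have $p^2\mid q-\epsilon$. Take a scalar $\alpha$ of order $p^2$. The map acting as $\alpha^2$ on $C_V(Q)$ and as $\alpha^{2-p}$ on $[V,Q]$ lies in $SL_p^\epsilon(q)$. Its image $z\in L$ has order $p$ and commutes with $u$, so $z\notin B$.

A $p$-element of $\Aut(L)$ centralizing $B$ is induced by a semilinear map that permutes these eigenspaces. It preserves $C_V(Q)$ and $[V,Q]$, so it normalizes $\gen z$ and hence centralizes $z$. Thus $z\in M$, and $z$ centralizes every $B'\in X_{>B}$. The relations $B'\leq B'\gen z\geq B\gen z$ contract $X_{>B}$.
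\end{proof}

\begin{proof}[Proof of Theorem \ref{thmL}]
The first assertion follows from Proposition \ref{criterion}, Proposition \ref{known}(6) and Lemmas \ref{field} and \ref{diagonal}. For the second, let $O=O_{p'}(G)$. By Sylow's theorem, the chains of $\A_p(G/O)$ correspond to the $O$-orbits of chains of $\A_p(G)$. Hence $\Lambda_{G/O}(gO)$ is the average of $\Lambda_G$ over $gO$, and $\Lambda_{G/O}\neq 0$ implies $\Lambda_G\neq 0$.
\end{proof}

\section{Normal $p'$-subgroups}

We turn to Theorem \ref{thmB} and Corollary \ref{cor}. The prime $p$ is again arbitrary, and $L$ is a normal $p'$-subgroup of $G$.

\begin{lemma}\label{retract}
There is a subgroup $H\leq G$ such that:
\begin{enumerate}
\item $G=LH$, and every element of order $p$ of $H$ that centralizes $L\cap H$ centralizes $L$;
\item $L\cap H$ is solvable;
\item $\A_p(H)$ is a topological retract of $\A_p(G)$.
\end{enumerate}
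\end{lemma}

\begin{proof}
Choose $H$ minimal subject to (1), and suppose that $K=L\cap H$ is not solvable. Let $R$ be its solvable radical, and let $M/R\leq K/R$ be a minimal normal subgroup of $H/R$. It is a product of copies of a simple $p'$-group $S$. By the classification, $\Aut(S)$ has cyclic Sylow $p$-subgroups, so its subgroups of order $p$ are conjugate. Hence there is a prime $\ell$ dividing $|S|$ such that no automorphism of order $p$ centralizes a Sylow $\ell$-subgroup of $S$.

Let $Q/R$ be a Sylow $\ell$-subgroup of $M/R$ and $H_1=N_H(Q)<H$. The Frattini argument gives $H=MH_1$ and $K=M(K\cap H_1)$. Suppose that $x\in H_1$ has order $p$ and centralizes $K\cap H_1$. It centralizes $Q$, so it normalizes each simple factor of $M/R$ and acts trivially on it. By coprime action $x$ centralizes $M$, hence $K$, and hence $L$. So $H_1$ satisfies (1). This contradiction proves (2).

To a chain $c$ of $\A_p(G)$ whose largest member $A$ has rank $s$, assign the subcomplex $\Psi(c)=\A_p(LA\cap H)$. This assignment preserves inclusions, and $\Psi(c)$ contains $c$ if $A\leq H$. By (2) and Proposition \ref{known}(5), $\Psi(c)$ is $(s-2)$-connected, while $\dim c\leq s-1$. We can therefore extend the identity of $\A_p(H)$ over $\A_p(G)$, one skeleton at a time, sending each $c$ into $\Psi(c)$.
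\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $H$ as in Lemma \ref{retract}, and put $K=L\cap H$ and $X=\A_p(G/L)$. For $\bar A\in X$ choose a lift $A\in\A_p(H)$. We also write $b$ for the total reduced Betti number of a poset. As $K$ is solvable, the Pulkus--Welker formula \cite{PW00} applies to $H$. In its homological form \cite[Theorem 2.5]{BWW05}, it reads
\[\tilde H_*(\A_p(H))\cong\tilde H_*(X)\oplus\bigoplus_{\bar A\in X}\tilde H_*\big(\A_p(KA)*X_{>\bar A}\big).\]

Let $\bar C=C_G(L)L/L$ and $\F=\{\bar A\in X:\bar A\cap\bar C=1\}$. If $\bar A\in\F$, then $A$ is faithful on $K$ by Lemma \ref{retract}(1). So $b(KA)\geq p$ by Proposition \ref{known}(3) and (5). Therefore
\[b(G)\geq b(H)\geq b(G/L)+p\sum_{\bar A\in\F}b(X_{>\bar A}).\]

On the other hand, $X-\F\simeq\A_p(\bar C)$. This poset is isomorphic to $\A_p(C_G(L))$, because $\bar C$ is the quotient of $C_G(L)$ by a central $p'$-subgroup. Add the members of $\F$ to $X-\F$ in order of decreasing rank. The link of $\bar A$ is then $X_{>\bar A}$, so adding it changes $b$ by at most $b(X_{>\bar A})$. Hence the last sum is at least $|b(C_G(L))-b(G/L)|$.
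\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
As $C$ is normal in $G$, we have $O_p(C)=1$ and $O_{p'}(C)\leq O_{p'}(G)$. So $O_{p'}(C)$ is central in $C$, and $O_p(C/O_{p'}(C))=1$. Theorem \ref{thmL} gives $\Lambda_C\neq 0$. Hence $b(C)>0$ over $\QQ$, and so over every field. Now apply Theorem \ref{thmB}.
\end{proof}

\section{The counterexamples}

In this section we prove Theorems \ref{thmLfalse} and \ref{thmEfalse} by means of an additive invariant. A \emph{marked group} is a group $K$ with an epimorphism onto $\ZZ/p$, whose kernel we denote by $K^0$. A direct product of marked groups is marked by the sum of the epimorphisms. For $g\in K^0$, Lemma \ref{attach} gives
\begin{equation}\label{delta}
\delta_K(g):=\Lambda_{K^0}(g)-\Lambda_K(g)=\sum_T\Lambda_{C_{K^0}(T)}(g),
\end{equation}
where $T$ runs over the subgroups of order $p$ of $C_K(g)$ not contained in $K^0$.

\begin{definition}
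If $e(K)\neq 0$, the \emph{weight} of $K$ is
\[w(K)=-\frac{\delta_K(1)}{e(K)}=1-\frac{e(K^0)}{e(K)}.\]
We call $K$ \emph{uniform} if $\delta_K=-w(K)\Lambda_K$ on all of $K^0$.
\end{definition}

\begin{lemma}\label{additive}
Let $K=K_1\times\dots\times K_m$, where each $K_i$ is marked, $O_p(K_i)=1$ and $e(K_i)\neq 0$. Then $O_p(K^0)=1$ and $w(K)=\sum_iw(K_i)$. If this sum is $1$, then $e(K^0)=0$. If moreover every $K_i$ is uniform, then $\Lambda_{K^0}=0$.
\end{lemma}

\begin{proof}
Since $K^0$ is normal, $O_p(K^0)\leq O_p(K)=1$. We claim that, for $g\in\prod_iK_i^0$,
\[\delta_K(g)=\sum_i\delta_{K_i}(g_i)\prod_{j\neq i}\Lambda_{K_j}(g_j).\]
Let $T=\gen{(t_1,\dots,t_m)}$ occur in \eqref{delta}. If two of the $t_i$ are nontrivial, then $\prod_i\gen{t_i}$ meets $K^0$ in a nontrivial central $p$-subgroup of $C_{K^0}(T)$, and the term of $T$ is zero. Otherwise $T\leq K_i$ for some $i$. Then $C_{K^0}(T)$ and $C_{K_i^0}(T)\times\prod_{j\neq i}K_j$ are both direct complements to $T$ in $C_K(T)$. Both contain $g$, so the natural isomorphism between them fixes $g$. The claim follows from Proposition \ref{known}(2).

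Taking $g=1$ gives the additivity of $w$. If the factors are uniform and $w(K)=1$, the claim shows that $\Lambda_{K^0}=\Lambda_K+\delta_K$ vanishes on $\prod_iK_i^0$. Every other element of $K^0$ has order divisible by $p$, so Proposition \ref{known}(3) finishes the proof.
\end{proof}

Two observations help to compute weights. First, if $e(K^0)\neq 0$ and $\delta_K(1)=\rho\,e(K^0)$ with $\rho\neq 1$, then
\[e(K)=(1-\rho)e(K^0),\qquad w(K)=\frac{\rho}{\rho-1}.\]
In this situation $K$ is uniform provided that $\delta_K=\rho\Lambda_{K^0}$.

Second, let $\mathbf G$ be $AGL_1$ or $PGL_2$. Let $K=\mathbf G(s^p)\rtimes\gen\sigma$ and $K^0=\mathbf G(s^p)$, where $\sigma$ is a field automorphism of order $p$. As $\mathbf G$ is connected, Lang's theorem shows that all subgroups of order $p$ outside $K^0$ are $K^0$-conjugate to $\gen\sigma$. So \eqref{delta} becomes
\begin{equation}\label{induced}
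\delta_K=\Ind_{\mathbf G(s)}^{\mathbf G(s^p)}\Lambda_{\mathbf G(s)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmLfalse}]
Let $p=2$ and let $s$ be odd. In both $AGL_1(s)$ and $PGL_2(s)$, the nontrivial unipotent elements form one class, with centralizers of order $s$. Denote by $c(s)$ the value of $\Lambda$ on this class.

The poset $\A_2(AGL_1(s))$ is discrete, and is equivariantly isomorphic to the affine line. So $\Lambda(g)$ is $1$ minus the number of fixed points of $g$. It vanishes off the unipotent elements, and $c(s)=1$.

Now let $J=PGL_2(s)$ with $s$ a power of $3$. This group has $2$-rank $2$. A semisimple element $g\neq 1$ of odd order has order prime to $6$, so it centralizes every member of $\A_2(J)^g$. Its centralizer is cyclic of even order $s\pm1$. Thus $\A_2(J)^g$ is a point and $\Lambda_J(g)=0$. By Proposition \ref{known}(3), $\Lambda_J$ vanishes off the unipotent elements.

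A unipotent element $u\neq 1$ centralizes no involution. So $\A_2(J)^u$ consists of four-groups $B=[B,u]$, and these lie in $L_2(s)$. The four-groups of $L_2(s)$ form one $J$-class, with normalizer $S_4$. Counting pairs, the number of them normalized by $u$ is
\[\frac{s(s^2-1)}{24}\cdot\frac{8}{s^2-1}=\frac s3.\]
Hence $c(s)=1-s/3$.

In either case, let $K=\mathbf G(s^2)\rtimes C_2$. By \eqref{induced} and Proposition \ref{known}(4), the functions $\delta_K$ and $\Lambda_{K^0}$ are supported on the two unipotent classes, and both have sum zero. They are therefore proportional. Evaluating at $u\neq 1$ gives the ratio $\rho=s\,c(s)/c(s^2)$.

For $K_1$ we have $s=9$ and $\rho=9(-2)/(-26)=9/13$, so $w(K_1)=-9/4$. For $K_2$ we have $\rho=s=13$, so $w(K_2)=13/12$. Both groups are uniform and have trivial $2$-core. Since
\[-\frac94+3\cdot\frac{13}{12}=1,\]
Lemma \ref{additive} applies.
\end{proof}

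For Theorem \ref{thmEfalse} we need a source of negative weights at every prime.

\begin{lemma}\label{wreath}
Let $J$ be marked, with $0<e(J)<|J|$ and $w(J)>0$. Mark $W=J\wr C_p$ by the sum of the markings on the base group, and by zero on $C_p$. Then $e(W)\neq 0$ and $w(W)<0$.
\end{lemma}

\begin{proof}
Let $B=J^p$ and $e=e(J)$. There are $|J|^{p-1}$ subgroups of order $p$ outside $B$. They are all conjugate to $C_p$, so they lie in $W^0$. Their centralizers in $B$ are conjugate to the diagonal copy of $J$, so they lie in $B^0$. By Lemmas \ref{attach} and \ref{additive},
\[e(W)=e^p-|J|^{p-1}e,\qquad e(W^0)=(1-p\,w(J))\,e^p-|J|^{p-1}e.\]
Hence $e(W^0)<e(W)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmEfalse}]
In each class we first give marked groups $F_1,F_2$ with $O_p(F_i)=1$, $0<|e(F_i)|<|F_i|$ and $w(F_i)=q_i/(q_i-1)$, where $q_1,q_2>1$ are coprime integers.

For class (1), take distinct primes $q_i\equiv 1\pmod p$ and the Frobenius groups $F_i=C_{q_i}\rtimes C_p$. Here $e(F_i^0)=1$ and $e(F_i)=1-q_i$.

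For class (2), take $F_i=PGL_2(s_i^p)\rtimes\gen\sigma$ with $s_1=p$ and $s_2=p^p$. If $s$ is a power of $p$, then $\A_p(PGL_2(s))$ has $s+1$ contractible components, so $e(PGL_2(s))=-s$. By \eqref{induced}, the ratio $\rho$ is $q_i=(s_i^{2p}-1)/(s_i^2-1)$, and $e(F_i)=s_i^p(q_i-1)$. The $q_i$ are coprime, since $q_2\equiv p\pmod{q_1}$ and $q_1\equiv 1\pmod p$.

In both cases, Lemma \ref{wreath} applies to $J=F_1\times F_1$. It gives a group $W$ in the same class, with $O_p(W)=1$ and $w(W)=-a/c$ for positive integers $a,c$. For each large integer $t$, write $1+ta=x_1q_1+x_2q_2$ with integers $x_i\geq 0$. Then
\[K=F_1^{\,x_1(q_1-1)}\times F_2^{\,x_2(q_2-1)}\times W^{\,tc}\]
has weight $1$. Both classes are closed under direct products and normal subgroups. By Lemma \ref{additive}, $G=K^0$ is as required.
\end{proof}

\begin{remark}
For an explicit solvable example at $p=2$, let $W=(S_3\times S_3)\wr C_2$. Then $e(W)=-128$ and $e(W^0)=-224$, so $w(W)=-3/4$. The dihedral group $D_{10}$ has weight $5/4$. Hence $G=(D_{10}\times D_{10}\times W\times W)^0$, of order $2^{11}3^85^2$, has $O_2(G)=1$ and $\chi(\A_2(G))=1$.
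\end{remark}

\appendix
\section{Primes in groups of Lie type}

This appendix supplies the prime used in Lemma \ref{field}. We keep the hypotheses of that lemma, and set $\epsilon=-1$ for unitary groups and $\epsilon=1$ otherwise. In the table, $\Phi_i$ is the $i$-th cyclotomic polynomial evaluated at $q$. The last column gives the dimension $d$ of the usual module for the covering group, which is the adjoint module for $E_8$.

\begin{center}\small
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Type & $m$ & $t$ & $m$ & $t$ & $d$\\ \hline
$L_n^\epsilon$ & $n$ & $(q^n-\epsilon^n)/(q-\epsilon)$ & $n-1$ & $q^{n-1}-\epsilon^{n-1}$ & $n$\\
$B_n,C_n$, $n$ odd & $2n$ & $q^n+1$ & $n$ & $q^n-1$ & $\leq 2n+1$\\
$B_n,C_n$, $n$ even & $2n$ & $q^n+1$ & $2n-2$ & $(q^{n-1}+1)(q^2-1)$ & $\leq 2n+1$\\
$D_n$, $n$ odd & $2n-2$ & $(q^{n-1}+1)(q+1)$ & $n$ & $q^n-1$ & $2n$\\
$D_n$, $n$ even & $2n-2$ & $(q^{n-1}+1)(q+1)$ & $n-1$ & $(q^{n-1}-1)(q-1)$ & $2n$\\
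${}^2D_n$ & $2n$ & $q^n+1$ & $2n-2$ & $(q^{n-1}+1)(q-1)$ & $2n$\\
$G_2$ & $6$ & $\Phi_6$ & $3$ & $\Phi_3$ & $7$\\
${}^3D_4$ & $12$ & $\Phi_{12}$ & $6$ & $\Phi_1\Phi_2^2\Phi_6^2$ & $8$\\
$F_4$ & $12$ & $\Phi_{12}$ & $8$ & $\Phi_8$ & $26$\\
$E_6$ & $9$ & $\Phi_9$ & $12$ & $\Phi_3\Phi_{12}$ & $27$\\
${}^2E_6$ & $18$ & $\Phi_{18}$ & $12$ & $\Phi_6\Phi_{12}$ & $27$\\
$E_7$ & $14$ & $q^7+1$ & $7$ & $q^7-1$ & $56$\\
$E_8$ & $30$ & $\Phi_{30}$ & $24$ & $\Phi_{24}$ & $248$\\
${}^2B_2$ & $4$ & $\Phi_4$ & $1$ & $\Phi_1$ & $4$\\
${}^2G_2$ & $6$ & $\Phi_6$ & $2$ & $\Phi_2$ & $7$\\
${}^2F_4$ & $12$ & $\Phi_{12}$ & $6$ & $\Phi_6$ & $26$\\ \hline
\end{tabular}
\end{center}

\begin{lemma}\label{primes}
There is a prime $\ell>p$ such that:
\begin{enumerate}
\item $\ell$ divides $|L|$ but not $|L_0|$;
\item if $p\neq r$, then $L$ has no element of order $p\ell$;
\item $\ell>d$, or else $L=E_8(q)$ and $2\ell>d$.
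\end{enumerate}
\end{lemma}

\begin{proof}
In each row, $p$ divides at most one of the two numbers $t$. In the first row, this is because $p\nmid\gcd(n,q-\epsilon)$. In the others, it follows because $p\geq 5$ divides both $\Phi_i$ and $\Phi_j$ only if $i/j$ is an integral power of $p$. Choose a pair $(m,t)$ with $p\nmid t$.

By Zsigmondy's theorem, there is a prime $\ell$ modulo which $\epsilon q_0$ has order $pm$. No exception occurs, since the required order of $q_0$ is a multiple of $p$. Then $\epsilon q$ has order $m$ modulo $\ell$. Also $\ell>pm\geq 5m$, and $\ell>10m$ if $m$ is odd. This gives (3); for $E_8$, note that a prime larger than $120$ is at least $127$.

The order formulas show that $\ell$ divides $|L|$. They also show that $\epsilon q_0$ has order less than $5m$ modulo any prime divisor of $|L_0|$ other than $r$. This gives (1).

Finally, by the lists of orders of maximal tori (see \cite[Section 1]{VV05}), a maximal torus of order divisible by $\ell$ has order dividing $t$. If $p\neq r$, an element of order $p\ell$ would be semisimple and would lie in such a torus. As $p\nmid t$, this proves (2).
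\end{proof}

\end{document}
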